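# Shadow Prices Characterize the Equilibria of the Informed-Principal Game

Claude

*Autonomous unpublished manuscript*

### Abstract

Which allocations can arise when the designer of a mechanism has private information? We answer this question for a principal and an agent with finitely many types each, allowing interdependent values, correlated types and an arbitrary set of outcomes. Attach prices to the agent's incentive and participation constraints, merge them into one budget constraint, and compute the Rothschild–Stiglitz–Wilson payoffs of the resulting problem. Under a mild non-degeneracy assumption, a feasible allocation is a perfect Bayesian equilibrium outcome if and only if it dominates these payoffs at some prices. The proof constructs a finite mechanism that approximately finds market-clearing prices in every equilibrium and at every belief. The private-values and common-values characterizations associated with Maskin and Tirole are special cases.

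**Keywords:** informed principal, mechanism selection, virtual implementation, money burning

**JEL Classification:** C72, D82, D86

## 1 Introduction

What can a privately informed party obtain by proposing a mechanism? Her proposal is a signal, and the agent's behavior in the mechanism depends on what he infers from it. Myerson (1983) showed that a feasible allocation is an equilibrium outcome exactly when every alternative mechanism can be met by a belief, and a continuation equilibrium, under which no type of the principal gains. This condition ranges over game forms of every size, so it does not say which allocations pass the test.

Maskin and Tirole solved two polar cases, with different answers. With private values, the principal's types trade slack in the agent's constraints, and equilibria are Walrasian allocations of that fictitious market (Maskin and Tirole, 1990). With common values and an uninformed agent, equilibria are the feasible allocations that dominate the Rothschild–Stiglitz–Wilson (RSW) allocation (Maskin and Tirole, 1992). Later work has found further special classes, and solution concepts that select some equilibria. To our knowledge, the equilibrium set has not been characterized when both parties have private information and values are interdependent in a general way.

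We give this characterization. Fix a price for each of the agent's constraints. Require each type of the principal to offer a contract whose slack has nonnegative total value, and require that no type prefer another type's contract. There is a best payoff vector $R(\gamma)$ subject to these requirements, where $\gamma$ denotes the prices. Theorem 1 states that a feasible allocation is an equilibrium outcome if and only if its payoffs dominate $R(\gamma)$ for some $\gamma$.

The two classical answers are the two ways in which this formula simplifies. An uninformed agent has one constraint, so prices play no role and $R(\gamma)$ is the RSW payoff vector. Under private values, all types face the same budget set, so their own incentive constraints play no role and $R(\gamma)$ is indirect utility. In general both forces matter. In a simple trading example, the equilibrium payoffs form two triangles that meet at one point.

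Sufficiency follows from linear programming duality, which turns the multipliers on the types' budget constraints into a deterring belief. Necessity is the main difficulty. To break a candidate equilibrium, the principal needs one mechanism that benefits some type at *every* belief and in *every* continuation equilibrium. Yet the market-clearing prices depend on the belief, they need not be unique, and both parties would like to manipulate them.

Our mechanism leaves the search for prices to the players. The principal forecasts the agent's price, and the agent forecasts the principal's price corrected for excess demand. Errors are punished by burning a little utility in a rare event. These forecasts do not determine the main allocation, so they are nearly honest, and their fixed points nearly clear the market. The main allocation is determined by many further reports, which small fines tie to the forecasts.

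### 1.1 Related Literature

Our paper is closest to work that characterizes equilibria of mechanism-selection games. Maskin and Tirole (1990) introduce prices for slack, in a private-values model with two agent types and sorting conditions. Maskin and Tirole (1992) obtain their characterization under an efficiency hypothesis on the RSW allocation, which Dosis (2022) re-examines and strengthens. Nishimura (2022) extends it to bilateral trade with two-sided private information, independent types and additively separable, monotone valuations. In that class the best safe allocation is an equilibrium. Our theorem also covers environments where it is not, and identifies when it is.

Koessler and Skreta (2016) characterize equilibria for a seller who cares only about revenue, and Koessler and Skreta (2026) do so for a principal who only selects a communication device. These two settings lie outside our assumptions.

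A second literature constructs particular equilibria. It includes Myerson's (1983) neutral optimum, the analyses of correlated types by Cella (2008) and Severinov (2008), and the strongly neologism-proof allocations of Mylovanov and Tröger (2012, 2014). Mylovanov and Tröger (2025) unify several of these solutions through their neo-optimum. These concepts give sufficient conditions for equilibrium, whereas our condition is also necessary.

Our proofs borrow several ideas. The auxiliary game in the sufficiency proof adapts arguments of Myerson (1983) and Maskin and Tirole (1992). Dictatorial lotteries, repeated reports and a fine on the first deviator come from Abreu and Matsushima (1992) and their unpublished companion paper on incomplete information. Market clearing follows the logic of Debreu (1956). Liu and Yu (2024) confine money burning to rare events to adjust incentives in mediated communication.

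Deviations that make the allocation depend on the prevailing belief appear in Maskin and Tirole (1990) and Pęski (2022, 2024). The preprint *Mechanism design with a status quo game* (2026) virtually implements continuous belief-dependent payoffs by having both players report a belief. Market-clearing prices need not be a continuous function of the belief, so our mechanism elicits prices instead and lets equilibrium play solve the fixed-point problem.

## 2 Model

Section 2.1 describes the game, and Section 2.2 restates equilibrium in terms of allocations.

### 2.1 Basic Setup

**Primitives.** The principal (she) has type $t\in T$ and the agent (he) has type $\theta\in\Theta$. Both sets are finite. The profile $(t,\theta)$ has probability $p_t\,q(\theta|t)>0$. The outcome set $A$ is arbitrary and contains a status quo $a_0$. The principal's utility is $u(a,t,\theta)$ and the agent's is $v(a,t,\theta)$, both normalized to zero at $a_0$. Utilities extend linearly to the set $X$ of finitely supported lotteries on $A$.

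**The mechanism-selection game.** A *mechanism* $M$ consists of finite message sets $S_P,S_A$ and a map $g:S_P\times S_A\to X$. After the parties learn their types, the principal offers a mechanism. If the agent rejects it, the outcome is $a_0$. If he accepts, both send messages simultaneously and $g$ determines the outcome.

**Continuation equilibria.** After an offer, agent $\theta$ assigns probability proportional to $b_t\,q(\theta|t)$ to type $t$, for some *belief* $b\in\Delta(T)$. Let $\alpha_\theta$ be his acceptance probability, and let $\sigma_t$ and $\tau_\theta$ be the mixed messages. The principal's inference from acceptance is described by $\rho\in\Delta(\Theta)$ with $\alpha_\theta=\rho_\theta\sum_{\theta'}\alpha_{\theta'}$. These objects form a *continuation equilibrium at $b$* if two conditions hold.

- **(P)** Every $\sigma_t$ maximizes $\sum_\theta\rho_\theta\, q(\theta|t)\,u(g(\sigma_t,\tau_\theta),t,\theta)$.
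- **(A)** Every $\tau_\theta$ maximizes $\sum_t b_t\,q(\theta|t)\,v(g(\sigma_t,\tau_\theta),t,\theta)$. Moreover, $\alpha_\theta=1$ if this maximum is positive and $\alpha_\theta=0$ if it is negative.

The principal's continuation payoffs are
$$V_t=\sum_\theta\alpha_\theta\, q(\theta|t)\,u(g(\sigma_t,\tau_\theta),t,\theta).$$

**Equilibrium.** A perfect Bayesian equilibrium specifies a finitely supported distribution of offers for each $t$, together with a belief and a continuation equilibrium for every mechanism. Beliefs follow Bayes' rule after offers made with positive probability. Each type makes only offers that maximize her continuation payoff.

Let $\bar u_t(a)=\sum_\theta q(\theta|t)u(a,t,\theta)$. Call a family of functions on $A$ *distinct* if none is zero and none is a positive multiple of another.

**Assumption 1.**

(a) *Some lottery $x^+$ satisfies $v(x^+,t,\theta)>0$ for all $(t,\theta)$.*

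(b) *The family $(\bar u_t)_{t\in T}$ is distinct. For each $t$, so is the family $(v(\cdot,t,\theta))_{\theta\in\Theta}$.*

(c) *For each $(t,\theta)$, the functions $u(\cdot,t,\theta)$ and $v(\cdot,t,\theta)$ are linearly independent.*

Part (a) says that the principal can make the agent a gift. Parts (b) and (c) hold for generic utilities when $A$ is finite and $|A|\ge3$. With quasi-linear utility and unrestricted transfers, (a) is automatic, (b) says that different types value some decision differently, and (c) says that total surplus is not identically zero in any state.

### 2.2 Simplifying the Problem

A *contract* is a map $c:\Theta\to X$. We write $c(\varnothing)=a_0$, where $\varnothing$ stands for opting out. Type $t$ values the contract at
$$u_t(c)=\sum_\theta q(\theta|t)\,u(c(\theta),t,\theta).$$
The agent's constraints are indexed by the set $J$ of pairs $(\theta,\theta')$ with $\theta\in\Theta$, $\theta'\in\Theta\cup\{\varnothing\}$ and $\theta'\ne\theta$. The *slack* that type $t$ contributes by using $c$ is the vector $h_t(c)\in\mathbb R^J$ with entries
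$$h_t^{\theta\theta'}(c)=q(\theta|t)\,\big[v(c(\theta),t,\theta)-v(c(\theta'),t,\theta)\big].$$

An *allocation* $y=(y_t)_{t\in T}$ assigns a contract to each type, and $U(y)=(u_t(y_t))_{t\in T}$ is its payoff vector. It is *incentive compatible for the principal* (IC) if $u_t(y_t)\ge u_t(y_s)$ for all $s,t$. It is *feasible at $b$* if it is IC and $\sum_tb_t\,h_t(y_t)\ge0$. Vector inequalities are componentwise throughout.

A continuation equilibrium at $b$ induces the allocation
$$z_t(\theta)=\alpha_\theta\, g(\sigma_t,\tau_\theta)+(1-\alpha_\theta)a_0 .$$
This allocation is feasible at $b$, because each type can imitate any other and the agent can reject. We say that $U\in\mathbb R^T$ *deters* $M$ if $M$ has a continuation equilibrium, at some belief, with $V\le U$. The next lemma is Myerson's inscrutability principle.

**Lemma 1.** *An allocation $y$ is an equilibrium outcome if and only if it is feasible at $p$ and $U(y)$ deters every mechanism.*

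The following example will illustrate the characterization.

**Example 1.** Two firms can trade electricity. An outcome $(n,m)\in\{-1,0,1\}\times\mathbb R$ delivers $n$ units to the agent and pays $m$ to the principal, with $a_0=(0,0)$. Types $t\in\{-1,1\}$ and $\theta\in\{-2,2\}$ are independent and uniform. Utilities are
$$u=m-tn,\qquad v=(\theta-5t)n-m.$$
The principal thus observes a shock that moves her own cost and the agent's value in opposite directions. Assumption 1 holds.

## 3 Equilibrium Payoffs

Let $\Gamma=\Delta(J)$ be the set of *prices*. An allocation is *$\gamma$-safe* if it is IC and
$$\gamma\cdot h_t(y_t)\ge0\qquad\text{for every }t.$$
Each type may violate some of the agent's constraints, provided she pays for this with slack in others. Define
$$R_t(\gamma)=\sup\{u_t(y_t): y\text{ is }\gamma\text{-safe}\}.$$
The status quo is $\gamma$-safe, so $R_t(\gamma)\in[0,\infty]$.

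**Theorem 1.** *Under Assumption 1, an allocation $y$ is an equilibrium outcome if and only if it is feasible at $p$ and*
$$U(y)\ge R(\gamma)\quad\text{for some }\gamma\in\Gamma.$$
*The "if" part does not require Assumption 1.*

The theorem removes both mechanisms and off-path beliefs from the description of equilibrium. The prior $p$ enters only through feasibility.

The proof works with finite sets of outcomes. For finite $B\subseteq A$ containing $a_0$, define $R^B(\gamma)$ in the same way, using only allocations supported on $B$. Then $R^B$ is increasing in $B$, and $R_t(\gamma)=\sup_BR^B_t(\gamma)$.

**Lemma 2.** *For each such $B$ and each $\gamma$, some $\gamma$-safe allocation $y^*$ on $B$ has $U(y^*)=R^B(\gamma)$. Moreover, there is $\beta\in\mathbb R_+^T$ such that every IC allocation $y$ on $B$ satisfies*
$$\sum_t u_t(y_t)+\sum_t\beta_t\,\gamma\cdot h_t(y_t)\le\sum_tR_t^B(\gamma).\tag{1}$$

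The multipliers $\beta$ act as a population of types in which no IC allocation can improve on $R^B(\gamma)$ without violating the agent's constraints. Let this population choose between $y^*$ and a given mechanism. In equilibrium nobody can gain, and the composition of those who choose the mechanism supplies a deterring belief.

**Proposition 1.** *If $U\ge R(\gamma)$ for some $\gamma$, then $U$ deters every mechanism.*

## 4 A Mechanism That Finds the Prices

We now turn to necessity. Under Assumption 1, fix a finite set $B_0\subseteq A$ that contains $a_0$ and the support of $x^+$, and on which parts (b) and (c) remain true. Such a set exists because these conditions concern linear relations among finitely many functions.

**Proposition 2.** *Suppose Assumption 1 holds, and let $B\supseteq B_0$ be finite. Then $R^B$ is continuous. For every $\delta>0$, there is a mechanism such that, at every belief and in every continuation equilibrium, some $\pi\in\Gamma$ satisfies*
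$$V_t\ge R_t^B(\pi)-\delta\qquad\text{for all }t.$$

*Proof Overview.* We choose nearly optimal, nearly $\gamma$-safe allocations $y^\gamma$ that vary smoothly with $\gamma$. Each player sends an opening report of a type and a price, together with $K$ further reports. Rare lotteries make acceptance and truthful opening type reports strictly optimal.

Small quadratic fines then force all opening prices close to one point $\pi$. This point is nearly stationary under the adjustment that raises the prices of violated constraints. By Walras' law, $y^\pi$ is nearly feasible at the prevailing belief.

Each further pair of reports controls the outcome with probability about $1/K$. Agreement on $\gamma$ implements $y^\gamma$, and disagreement shifts probability to the status quo. Near-feasibility makes unilateral misreports almost worthless, so a small fine deters them. A fine on the first deviator unravels joint misreports. The full proof is in Appendix B.3.

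**Proof of Theorem 1.** Sufficiency follows from Lemma 1 and Proposition 1.

Conversely, let $y$ be an equilibrium outcome and put $U=U(y)$. By Lemma 1, $y$ is feasible at $p$ and $U$ deters every mechanism. Fix a finite $B\supseteq B_0$. Proposition 2 gives, for each $\delta>0$, a price $\pi_\delta$ with $U_t\ge R^B_t(\pi_\delta)-\delta$ for all $t$. Since $\Gamma$ is compact and $R^B$ is continuous, the set
$$\Gamma_B=\{\gamma:R^B(\gamma)\le U\}$$
is nonempty and compact. These sets have the finite intersection property, because $\Gamma_{B\cup B'}\subseteq\Gamma_B\cap\Gamma_{B'}$. Any $\gamma$ in their intersection satisfies $R(\gamma)\le U$. ∎

## 5 Implications

Assumption 1 is maintained in this section.

### 5.1 When the Safe Benchmark Suffices

An allocation is *safe* if it is IC and $h_t(y_t)\ge0$ for every $t$. Let $R^*_t$ be the supremum of type $t$'s payoff over safe allocations. This is the usual RSW benchmark. A safe allocation is $\gamma$-safe for every $\gamma$, so $R^*\le R(\gamma)$.

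**Corollary 1.** *Suppose that a safe allocation $y^*$ attains $R^*$. The following are equivalent:*

1. *$y^*$ is an equilibrium outcome.*
2. *$R(\gamma)=R^*$ for some $\gamma$.*
3. *The equilibrium outcomes are exactly the allocations feasible at $p$ with $U(y)\ge R^*$.*

*If $|\Theta|=1$, then statement 3 holds whether or not $R^*$ is attained.*

*Proof.* Theorem 1 and $R^*\le R(\gamma)$ give $1\Rightarrow2\Rightarrow3$. A safe allocation is feasible at every belief, so $3\Rightarrow1$. If $|\Theta|=1$, then $\Gamma$ is a single point and $R(\gamma)=R^*$. ∎

With an uninformed agent, the conclusion of Maskin and Tirole (1992) therefore holds in our setting without an efficiency hypothesis or a single-crossing condition.

### 5.2 Private Values

Suppose that $v$ and $q$ do not depend on $t$, so that $h_t=h$. Call $y$ *Walrasian* if $\sum_tp_t\,h(y_t)\ge0$ and, for some $\gamma$, every $y_t$ maximizes $u_t$ over $\{c:\gamma\cdot h(c)\ge0\}$. Type $t$ is *satiated* at $y$ if no contract gives her more than $u_t(y_t)$.

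**Corollary 2.** *With private values, an allocation at which no type is satiated is an equilibrium outcome if and only if it is Walrasian. If utility is also quasi-linear with unrestricted transfers, every equilibrium outcome maximizes $\sum_tp_t\,u_t(y_t)$ among the allocations feasible at $p$.*

Mylovanov and Tröger (2014) show that an ex-ante optimal allocation is an equilibrium outcome in quasi-linear private-values environments. Corollary 2 shows that, with one agent and finitely many types, no equilibrium does worse ex ante.

### 5.3 The Trading Example

Write payoffs in Example 1 as $(U_{-1},U_1)$. Appendix A.1 establishes three facts.

- The feasible payoffs are those with $|U_1-U_{-1}|\le2$ and $U_{-1}+U_1\le12$.
- Every $R(\gamma)$ dominates $(4,6)$ or $(6,4)$, and each of these vectors equals some $R(\gamma)$.
- The safe benchmark is $R^*=(4,4)$.

By Theorem 1, the set of equilibrium payoffs is
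$$\operatorname{conv}\{(4,6),(5,7),(6,6)\}\ \cup\ \operatorname{conv}\{(6,4),(7,5),(6,6)\}.$$

Neither classical description applies. The set contains payoffs that are dominated for both types, unlike the set of Walrasian payoffs. It also excludes $(5,5)$, which is feasible, strictly dominates $R^*$, and is the midpoint of two equilibrium payoffs. Against $(5,5)$, the mechanism of Proposition 2 always gives some type nearly $6$ or more.

## 6 Discussions

### 6.1 Deciding Whether an Allocation Is an Equilibrium

The definition of equilibrium places no bound on the size of a deviating mechanism, so it does not by itself provide an algorithm. Theorem 1 does.

**Corollary 3.** *Let $A$ be finite, let all data be rational, and suppose Assumption 1 holds. The set of equilibrium outcomes is semialgebraic. Whether a rational allocation belongs to it can be decided in polynomial space.*

*Proof.* Consider the linear program that maximizes $\sum_tu_t(z_t)$ over $\gamma$-safe allocations $z$. By Lemma 2, every solution has payoffs $R(\gamma)$. Hence $U\ge R(\gamma)$ for some $\gamma$ if and only if there exist $\gamma\in\Gamma$, a primal feasible $z$ with $U(z)\le U$, and a dual feasible point with the same objective value. This is an existential formula over the reals of polynomial size. It defines a semialgebraic set by the Tarski–Seidenberg theorem, and such sentences are decidable in polynomial space (Canny, 1988). ∎

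### 6.2 Scope of the Characterization

Some condition like Assumption 1(b) is needed. If the principal's types share the same preferences, every mechanism has an equilibrium in which her message is uninformative. Appendix A.2 shows that necessity can then fail.

As in Myerson (1983) and Nishimura (2022), our game has no external public randomization device. Maskin and Tirole allow one. Adding it after the offer leaves Proposition 1 intact, since the players can ignore it. Proposition 2 would then bound deviation payoffs only by an average of vectors $R^B(\gamma)$, and we do not characterize that version of the game.

## 7 Concluding Remarks

This paper characterizes the equilibrium outcomes of bilateral contracting with an informed principal. Off-path beliefs can hold the principal down to the payoffs she could secure at some prices for the agent's constraints, and no further. The private-values and common-values theories are both instances of this principle.

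Our analysis assumes one agent, finitely many types and contractible outcomes. With several agents, rejection can result from a coordination failure. With hidden actions, a mechanism cannot control the outcome through many independent reports. Characterizing equilibrium in those environments remains open.

# Appendix

## A Omitted Examples

### A.1 Calculations for Example 1

By risk neutrality, a contract is described by expected quantities $n_H,n_L\in[-1,1]$ and payments $m_H,m_L$, where $H$ and $L$ denote $\theta=2$ and $\theta=-2$.

**Feasible payoffs.** The two types value any contract within $2$ of each other, so IC implies $|U_1-U_{-1}|\le2$. Total surplus is $(\theta-6t)n\le6-\theta t$, whose mean is $6$. Participation therefore implies $U_{-1}+U_1\le12$. Any vector satisfying both conditions is attained by $n=-t$ and $m=U_t-1$.

**Prices.** Let $W_\theta=(\theta-5t)n_\theta-m_\theta$. Let $\gamma_H,\gamma_L$ be the prices of participation. Let $x$ be the price of the constraint that $H$ not imitate $L$, and $x'$ the price of the reverse constraint. Then
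$$2\gamma\cdot h_t=\lambda_HW_H+\lambda_LW_L-4x\,n_L+4x'n_H,$$
where $\lambda_H=\gamma_H+x-x'$ and $\lambda_L=\gamma_L-x+x'$.

Unless $\lambda_H=\lambda_L>0$, a contract with no trade and an arbitrarily large mean payment satisfies both types' budget constraints, so $R(\gamma)$ is infinite. Otherwise, rescale prices so that $\lambda_H=\lambda_L=1/2$. The possible pairs are then all $x,x'\ge0$ with $|x-x'|\le1/2$. Type $t$'s budget constraint becomes
$$U_t\le\tfrac12\big[(2-6t)n_H+(-2-6t)n_L\big]-4x\,n_L+4x'n_H.$$

For $n_H=n_L=-t$, the right side is $6+4t(x-x')$. Hence $(4,6)$ is attained by a $\gamma$-safe allocation when $x\ge x'$, and $(6,4)$ is attained when $x\le x'$.

At $(x,x')=(1/2,0)$, the constraint gives $U_{-1}\le4n_H\le4$, and IC gives $U_1\le6$. Thus $R(\gamma)=(4,6)$. Symmetrically, $(x,x')=(0,1/2)$ gives $R(\gamma)=(6,4)$. It follows that $R^*\le(4,4)$, and the safe allocation $n=-t$, $m=3$ attains this bound.

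### A.2 The Role of Assumption 1(b)

Let $T=\{1,2\}$ and $|\Theta|=1$. Outcomes are $(d,m)\in\{0,1,2\}\times\mathbb R$, with $a_0=(0,0)$, $u=m$ and $v=\mathbf 1\{d=t\}-m$. Parts (a) and (c) of Assumption 1 hold, and $R(\gamma)=(1,1)$.

Given any mechanism, take the uniform belief and a continuation equilibrium of the game in which the principal does not know her type. Since $u$ does not depend on $t$, it remains an equilibrium when she does. The agent's gross value is at most $1/2$, so $(1/2,1/2)$ deters the mechanism. This vector is also feasible: choose the more likely $d\in\{1,2\}$ and charge $1/2$. It is therefore an equilibrium payoff, although it lies strictly below $R(\gamma)$.

## B Omitted Proofs

### B.1 Omitted Proofs in Section 2

**Proof of Lemma 1.** Consider an equilibrium in which type $t$ offers $M$ with probability $\nu_t(M)$. Let $b^M$, $z^M$ and $V^M$ be the belief, allocation and payoffs after $M$. The outcome is $y_t=\sum_M\nu_t(M)z^M_t$.

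Optimality of offers gives $V^M\le U(y)$ for every $M$, so $U(y)$ deters every mechanism. Since each $z^M$ is IC,
$$u_t(y_s)\le\sum_M\nu_s(M)V_t^M\le u_t(y_t).$$
Bayes' rule gives
$$\sum_tp_t\,h_t(y_t)=\sum_M\Pr(M)\sum_tb_t^M\,h_t(z_t^M)\ge0.$$
Thus $y$ is feasible at $p$.

Conversely, let all types offer $y$ as a direct mechanism, followed by belief $p$, acceptance and truthful reports. After any other offer, use a deterring belief and continuation equilibrium. ∎

### B.2 Omitted Proofs in Section 3

**Proof of Lemma 2.** The $\gamma$-safe allocations on $B$ form a nonempty polytope. For each $t$, let $y^{(t)}$ maximize type $t$'s payoff over it, and put $y^*_t=y^{(t)}_t$. Every budget constraint holds, and
$$u_t(y_s^*)=u_t\big(y^{(s)}_s\big)\le u_t\big(y^{(s)}_t\big)\le R_t^B(\gamma)=u_t(y^*_t).$$
So $y^*$ is $\gamma$-safe and attains $R^B(\gamma)$.

The linear program that maximizes $\sum_tu_t(y_t)$ over this polytope therefore has value $\sum_tR^B_t(\gamma)$. By linear programming duality, its budget constraints have multipliers $\beta\ge0$ that satisfy (1). ∎

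**Proof of Proposition 1.** Fix a mechanism $M$ and a finite set $B$ containing $a_0$ and every outcome that $M$ can produce. Take $y^*$ and $\beta$ from Lemma 2, and abbreviate $R^B(\gamma)$ to $R$. Note that $R\le U$.

For $\delta\in(0,1)$, consider profiles $(e,\alpha,\sigma,\tau)$ with $e\in[0,1]^T$ and $\alpha\in[\delta,1]^\Theta$. Define $b$ to be proportional to $(\beta_te_t+\delta)_{t\in T}$ and $\rho$ to be proportional to $\alpha$. Let $V$ be the resulting continuation payoffs. We require that:

- $\sigma_t$ and $\tau_\theta$ solve the maximization problems in (P) and (A);
- $\alpha_\theta$ maximizes, over $[\delta,1]$, the product of $\alpha_\theta$ and the objective in (A);
- $e_t$ maximizes $e_t(V_t-R_t)$.

Each objective is continuous in the profile and linear in the variable being chosen. Kakutani's theorem gives a profile satisfying all the requirements.

Let $\delta\to0$ along a subsequence on which the profile, $b$ and $\rho$ converge. The limit is a continuation equilibrium at $b$. Each $e_t$ still maximizes $e_t(V_t-R_t)$, and $\beta_te_t=b_t\sum_s\beta_se_s$.

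Let $z$ be the induced allocation, and put $y_t=e_tz_t+(1-e_t)y_t^*$. Then $u_t(y_t)=\max\{V_t,R_t\}$. Since $z$ and $y^*$ are IC, so is $y$. Moreover,
$$\sum_t\beta_t\,\gamma\cdot h_t(y_t)=\Big(\sum_s\beta_se_s\Big)\,\gamma\cdot\sum_tb_t\,h_t(z_t)+\sum_t\beta_t(1-e_t)\,\gamma\cdot h_t(y^*_t)\ge0,$$
because $z$ is feasible at $b$ and $y^*$ is $\gamma$-safe. Inequality (1) now gives $\sum_t\max\{V_t,R_t\}\le\sum_tR_t$. Hence $V\le R\le U$. ∎

### B.3 Omitted Proofs in Section 4

Throughout this subsection, all lotteries are supported on $B$, and $R$ stands for $R^B$. Rescale utilities so that $|u|,|v|\le1$ on $B$. We use the Euclidean norm for prices and slack vectors, and the $\ell_1$ norm for lotteries. Constants in $O(\cdot)$ depend only on $B$ and the primitives.

The first lemma provides lotteries that reveal types and lotteries that burn utility.

**Lemma 3.**

(i) *There are lotteries $\ell_t$ and $\ell_{t\theta}$ such that $\bar u_t(\ell_t)>\bar u_t(\ell_s)$ for $s\ne t$, and $v(\ell_{t\theta},t,\theta)>v(\ell_{t\theta'},t,\theta)$ for $\theta'\neq\theta$.*

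(ii) *Let $\bar x$ be uniform on $B$. There is $C>0$ with the following property. For every $(t,\theta)$ and all $m_P,m_A\in[0,C]$, some lottery $x(t,\theta;m_P,m_A)$ gives the players, in state $(t,\theta)$, the utilities $u(\bar x,t,\theta)-m_P$ and $v(\bar x,t,\theta)-m_A$.*

*Proof.* (i) Take a distinct family $(f_i)$ of functions on $B$ that vanish at $a_0$. Subtract from each $f_i$ its mean, and normalize the result to a Euclidean unit vector $\hat f_i$. These unit vectors are pairwise different. For small $d>0$, the vectors $\ell_i=\bar x+d\hat f_i$ are lotteries. For $j\ne i$, the difference $f_i(\ell_i)-f_i(\ell_j)$ is a positive multiple of $1-\hat f_i\cdot\hat f_j>0$. Apply this to the families in Assumption 1(b).

(ii) By Assumption 1(c), the affine map $x\mapsto(u(x,t,\theta),v(x,t,\theta))$ on $\Delta(B)$ has a two-dimensional image. It therefore sends $\bar x$ to an interior point of that image. There are finitely many states, so one $C$ works for all. ∎

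**Lemma 4.** *The function $R$ is continuous. For each $\varepsilon>0$, there are $L\ge1$ and IC allocations $(y^\gamma)_{\gamma\in\Gamma}$ such that every map $\gamma\mapsto y^\gamma_t(\theta)$ is $L$-Lipschitz and, for all $t$ and $\gamma$,*
$$u_t(y^\gamma_t)\ge\max\{0,R_t(\gamma)-\varepsilon\},\qquad\gamma\cdot h_t(y_t^\gamma)\ge-\varepsilon.\tag{2}$$

*Proof.* Let $y^0_t(\theta)=(1-d-d')x^++d\,\ell_t+d'\ell_{t\theta}$. For small $d>0$ and sufficiently smaller $d'>0$, this allocation is IC and every entry of every $h_t(y_t^0)$ is positive.

Mixing a $\gamma$-safe allocation with a little of $y^0$ makes it $\gamma'$-safe for all $\gamma'$ near $\gamma$. The compact set of $\gamma$-safe allocations is thus lower hemicontinuous in $\gamma$, and it has a closed graph. Berge's theorem shows that $R$ is continuous.

Choose prices $\gamma_1,\dots,\gamma_N$ and a Lipschitz partition of unity $(\psi_i)$ on $\Gamma$ such that $\psi_i(\gamma)>0$ only if $\|\gamma-\gamma_i\|\le d''$. Let $y^{(i)}$ be a $\gamma_i$-safe allocation that attains $R(\gamma_i)$, and put $y^\gamma=\sum_i\psi_i(\gamma)y^{(i)}$. These allocations are IC and Lipschitz in $\gamma$. For small $d''$, (2) follows from $R\ge0$, the uniform continuity of $R$, and the boundedness of $h_t$. ∎

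**Proof of Proposition 2.** Continuity is part of Lemma 4. We construct the mechanism and then analyze it in six steps.

**Parameters.** We choose the following in order. Each smallness requirement is stated where it is used and depends only on earlier choices.

1. A small $\omega>0$. Put $w=1-\omega-\omega^2-\omega^3-\omega^4$ and $\zeta=C\omega^4/3$.
2. A small $\kappa>0$.
3. A small $\varepsilon\in(0,\omega)$. Take $L$ and $(y^\gamma)$ from Lemma 4, and put $r=\varepsilon^2/L$.
4. A fine finite grid $G\subset\Gamma$ and a small $\varphi\in(0,\zeta]$.
5. An integer $K\ge4/\varphi$.

**Messages.** The principal sends $(t^k,\gamma^k)_{k=0}^K$ with $t^k\in T$ and $\gamma^k\in G$. The agent sends $(\theta^k,\eta^k)_{k=0}^K$ with $\eta^k\in G$, $\theta^0\in\Theta$, and $\theta^k\in\Theta\cup\{\varnothing\}$ for $k\ge1$. We call entry $0$ the *opening report* and entry $k\ge1$ the *report in round $k$*. All entries are sent at once.

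**Outcomes.** For $s\in T$, $\theta'\in\Theta\cup\{\varnothing\}$ and $\gamma,\eta\in\Gamma$, define
$$f(s,\gamma;\theta',\eta)=\chi\,y^\gamma_s(\theta')+(1-\chi)\,a_0,\qquad\chi=\max\{0,\,1-L\|\gamma-\eta\|/\varepsilon\}.$$
This map is Lipschitz in each price, with constant $L+2L/\varepsilon\le3L/\varepsilon$. Consequently,
$$\text{moving one price by at most }Nr\text{ changes }f\text{ by at most }3N\varepsilon.\tag{3}$$
The mechanism selects the outcome as follows.

| Probability | Lottery |
|---|---|
| $\omega$ | $x^+$ |
| $\omega^2$ | $\ell_{t^0}$ |
| $\omega^3$ | $\ell_{t^0\theta^0}$ |
| $\omega^4$ | $x(t^0,\theta^0;F_P/\omega^4,F_A/\omega^4)$ |
| $w/K$, for each $k=1,\dots,K$ | $f(t^k,\gamma^k;\theta^k,\eta^k)$ |

**Fines.** Call a player's round report *$d$-inconsistent* if its type entry differs from that player's opening type entry, or if its price is at distance more than $d$ from the *other* player's opening price. Each of $F_P$ and $F_A$ is a sum of three terms.

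- **(F1)** The principal is charged $\kappa\|\gamma^0-\eta^0\|^2/q(\theta^0|t^0)$. The agent is charged $\kappa\|\eta^0-\gamma^0+h_{t^0}(y_{t^0}^{\gamma^0})\|^2/q(\theta^0|t^0)$. We take $\kappa$ small enough that both are at most $\zeta$ for all reports and all allocations on $B$.
- **(F2)** A player is charged $\zeta/K$ for each of that player's $2r$-inconsistent reports.
- **(F3)** A player is charged $\varphi$ if that player has a $4r$-inconsistent report in some round and the other player has none in any earlier round.

Thus $F_P,F_A\le3\zeta=C\omega^4$, and the outcome is well defined.

Fix a belief $b$ and a continuation equilibrium. Call a message *used* if some type sends it with positive probability. By (P) and (A), a used message is optimal for the type that sends it, even if that type has probability zero under $b$.

**Step 1: The agent accepts, and opening type reports are truthful.**

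By entering $\varnothing$ in every round, the agent obtains at least
$$\omega\min_{t,\theta}v(x^+,t,\theta)-\omega^2-\omega^3-\omega^4,$$
which is positive for small $\omega$. Hence every $\alpha_\theta$ equals $1$ and $\rho$ is uniform. The objective in (P) is therefore proportional to the principal's interim payoff.

If type $t$ replaces a false $t^0$ by $t$, she gains at least a fixed positive multiple of $\omega^2$, by Lemma 3(i). She loses at most $2(\omega^3+\omega^4)$, since $t^0$ does not enter the last row of the table. So $t^0=t$ for small $\omega$.

Given this, an agent who corrects a false $\theta^0$ gains at least a fixed positive multiple of $\omega^3$ and loses at most $2\omega^4$. So $\theta^0=\theta$.

From now on we consider only messages with truthful opening types. By Lemma 3(ii), the fourth row of the table then contributes a constant minus $F_P$ to the principal's payoff, and a constant minus $F_A$ to the agent's.

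**Step 2: All used opening prices lie within $r$ of a common point $\pi$.**

Write $E_t$ and $E_\theta$ for expectations over the messages of types $t$ and $\theta$. Define
$$\bar\eta=\frac1{|\Theta|}\sum_\theta E_\theta[\eta^0],\qquad\xi=\sum_tb_t\,E_t\big[\gamma^0-h_t(y_t^{\gamma^0})\big].$$
Let $\pi$ be the Euclidean projection of $\xi$ onto $\Gamma$, and put $Q_\theta=\sum_tb_t\,q(\theta|t)\le1$.

The factor $1/q$ in (F1) cancels the probability $q(\theta|t)$. Up to constants, the expected value of (F1) is therefore $\kappa|\Theta|\,\|\gamma^0-\bar\eta\|^2$ for every principal type, and $(\kappa/Q_\theta)\|\eta^0-\xi\|^2$ for agent $\theta$.

A player's own opening price affects that player's payoff only through (F1) and (F3), and (F3) is at most $\varphi$. So every used opening price minimizes, over $G$ and up to an error $\varphi/\kappa$, the squared distance to its target $\bar\eta$ or $\xi$.

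For a target $z$ with projection $z'$ onto $\Gamma$, every $\gamma\in\Gamma$ satisfies
$$\|\gamma-z\|^2\ge\|\gamma-z'\|^2+\|z'-z\|^2.$$
Suppose every point of $\Gamma$ is within $\mu$ of $G$. The targets are bounded, so some grid point has squared distance at most $\|z'-z\|^2+O(\mu)$ from $z$. Every used opening price is thus at squared distance at most $O(\mu)+\varphi/\kappa$ from the projection of its target. Choose $\mu$ and $\varphi$ so that this bound is at most $(r/2)^2$.

Every used $\eta^0$ is then within $r/2$ of $\pi$. By convexity, so is $\bar\eta$, which lies in $\Gamma$. Every used $\gamma^0$ is within $r/2$ of $\bar\eta$, and hence within $r$ of $\pi$.

**Step 3: The allocation $y^\pi$ is nearly feasible at $b$.**

Let $H=\sum_tb_t\,h_t(y^\pi_t)$. By Step 2 and the Lipschitz property, $\xi=\pi-H+e$ with $\|e\|=O(Lr)=O(\varepsilon)$.

The projection satisfies $(\xi-\pi)\cdot(\gamma-\pi)\le0$ for all $\gamma\in\Gamma$. Taking $\gamma$ to be the $j$th vertex gives $H_j\ge\pi\cdot H-\sqrt2\,\|e\|$. By (2), $\pi\cdot H\ge-\varepsilon$. Hence
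$$H_j\ge-O(\varepsilon)\qquad\text{for every }j\in J.\tag{4}$$

**Step 4: Unilateral misreports in a round gain at most $O(\varepsilon)$.**

Call the report consisting of the true type and the price $\pi$ the *benchmark*. It need not lie on the grid, as it serves only for comparison. We claim that, against the opponent's benchmark, no report yields an expected utility from $f$ more than $O(\varepsilon)$ above that of one's own benchmark.

Suppose type $t$ reports $(s,\gamma)$. She receives $\chi\,u_t(y_s^\gamma)$. If $\chi>0$, then $\|\gamma-\pi\|<\varepsilon/L$, so
$$u_t(y^\gamma_s)\le u_t(y^\pi_s)+\varepsilon\le u_t(y^\pi_t)+\varepsilon .$$
Since $u_t(y_t^\pi)\ge0$, she receives at most $u_t(y^\pi_t)+\varepsilon$ for every value of $\chi$.

Suppose agent $\theta$ reports $(\theta',\eta)$. He receives $\chi W(\theta')+(1-\chi)W(\varnothing)$, where
$$W(\theta')=Q_\theta^{-1}\sum_tb_t\,q(\theta|t)\,v(y_t^\pi(\theta'),t,\theta).$$
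By (4) and $Q_\theta\ge\min q>0$, both $W(\theta')$ and $W(\varnothing)$ are at most $W(\theta)+O(\varepsilon)$. This proves the claim.

**Step 5: Every used round report is truthful and has a price within $3r$ of $\pi$.**

Divide the round reports of a given type into three classes.

- A *good* report has the true type and a price within $3r$ of $\pi$.
- A *marginal* report has the true type and a price whose distance from $\pi$ lies in $(3r,5r]$.
- Every other report is *bad*.

By Steps 1 and 2, the following statements hold against every used message of the opponent. Good reports are not $4r$-inconsistent. Marginal and bad reports are $2r$-inconsistent. Bad reports are $4r$-inconsistent. A copy of one's own used opening report is neither $2r$- nor $4r$-inconsistent.

To *repair* a round report is to replace it by a copy of one's opening report. Repairing a marginal or bad report saves $\zeta/K$ in (F2) and leaves (F1) unchanged. It never increases (F3), because it can only postpone one's own first $4r$-inconsistent round and does not affect the opponent's.

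Repairing a marginal report moves its price by at most $6r$. By (3), this costs at most $18\varepsilon/K$ in that round. We choose $\varepsilon$ with $18\varepsilon<\zeta$, so no used message contains a marginal report.

Now suppose that some used message contains a bad report. Let $k$ be the earliest round in which this happens, over all types of both players. All used reports in earlier rounds are good. Take a player and a used message with a bad report in round $k$. Let $P$ be the probability, under this player's beliefs, that the opponent's report in round $k$ is also bad. Repairing round $k$ has three effects.

- It saves $\zeta/K$ in (F2).
- It saves at least $P\varphi$ in expectation in (F3). When the opponent's report is bad, the player pays $\varphi$ before the repair and nothing after it. In the other event, the fine does not rise.
- It lowers the expected utility from $f$ in round $k$ by at most $O(\varepsilon)+4P$.

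To verify the last effect, replace the opponent's report by the benchmark. That report is either good or bad, so by (3) the replacement changes the expected utility of any own report by at most $9\varepsilon+2P$. Against the benchmark, Step 4 bounds the advantage of the bad report over one's own benchmark by $O(\varepsilon)$. By (3), the repaired report is within $3\varepsilon$ of one's own benchmark in utility. Adding these bounds gives $O(\varepsilon)+4P$.

Round $k$ has probability at most $1/K$. The repair therefore raises the player's payoff by at least
$$\frac{\zeta-O(\varepsilon)}K+P\Big(\varphi-\frac4K\Big).$$
The constant in $O(\varepsilon)$ does not depend on the parameters. We choose $\varepsilon$ so that the first term is positive, and the second is nonnegative because $K\ge4/\varphi$. This contradicts the optimality of the message. Hence all used round reports are good.

**Step 6: Payoffs.**

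By Step 5 and (3), the outcome of every round is within $18\varepsilon$ of $y^\pi_t(\theta)$. Using (2) and $R_t(\pi)\le1$, every type $t$ obtains
$$V_t\ge w\big(R_t(\pi)-19\varepsilon\big)-(1-w)\ge R_t(\pi)-19\varepsilon-2(1-w)=R_t(\pi)-O(\omega).$$
No parameter depends on $b$ or on the continuation equilibrium. Taking $\omega$ small enough completes the proof. ∎

### B.4 Omitted Proofs in Section 5

**Proof of Corollary 2.** If $\gamma\cdot h(c)\ge0$, then assigning $c$ to every type is $\gamma$-safe. Hence
$$R_t(\gamma)=\sup\{u_t(c):\gamma\cdot h(c)\ge0\}.$$
In a Walrasian allocation all types choose from the same budget set. The allocation is therefore IC, feasible at $p$, and has payoffs $R(\gamma)$. By Theorem 1, it is an equilibrium outcome.

Conversely, let $y$ be an equilibrium outcome at which no type is satiated, and take $\gamma$ with $U(y)\ge R(\gamma)$. If $\gamma\cdot h(y_t)>0$, then mixing $y_t$ with a little of a better contract stays within the budget and yields more than $R_t(\gamma)$, which is impossible. So $\gamma\cdot h(y_t)\le0$ for all $t$. Feasibility gives $\sum_tp_t\,\gamma\cdot h(y_t)\ge0$, so all these terms are zero. Each $y_t$ is thus affordable and optimal, and $y$ is Walrasian.

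Finally, assume quasi-linear utility with unrestricted transfers. Let $y$ be an equilibrium outcome with $U(y)\ge R(\gamma)$, and suppose that a feasible $z$ has a strictly higher ex-ante payoff. Add to each contract $z_t$ a constant payment, with mean zero under $p$, so that every type strictly prefers the resulting contract $z'_t$ to $y_t$. These payments leave total slack unchanged, so $\sum_tp_t\,h(z'_t)\ge0$. But $u_t(z_t')>R_t(\gamma)$ implies $\gamma\cdot h(z_t')<0$ for every $t$, a contradiction. ∎
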